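\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\mathrm{T}}

\begin{document}

\title{Almost Uniform Sampling of Orthogonal Arrays, Designs and $t$-wise Uniform Permutations in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthogonal arrays, block designs and $t$-wise uniform families of permutations are lists of words in which every pattern on $t$ positions occurs exactly as often as it does on average. Kuperberg, Lovett and Peled (2017) proved that such balanced lists of polynomial length exist, by showing that a random list is balanced with positive but exponentially small probability. They left open the problem of finding one efficiently. We solve this problem for every fixed $t$, and our algorithm also draws the list almost uniformly. For every length $N$ above a polynomial threshold at which a balanced list exists, it runs in expected time polynomial in $N$ and always returns a balanced list. Its output is within $N^{-\gamma}$ of the uniform law in total variation, where $\gamma>0$ depends only on $t$. The method plants switches in the list which change the pattern counts in a known way but are statistically invisible. They are built recursively from samples of strength $t-1$. As applications we generate random partial Hadamard matrices, and exactly $t$-wise uniform sets of permutations of polynomial size.

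\emph{Some key words}: Orthogonal Arrays, Block Designs, $t$-wise Uniform Permutations, Partial Hadamard Matrices, Sequential Sampling, Local Limit Theorem.
\end{abstract}

\section{Introduction}

Exactly balanced lists of words are basic objects in experimental design, coding theory and derandomization; see Hedayat et al.\ (1999) and Kuperberg et al.\ (2017). The words have length $n$ and use an alphabet of $q$ symbols. They are taken from a \emph{word space} $\Omega$ of one of three types:
\begin{itemize}
\item[(O)] all words in $\{0,\dots,q-1\}^n$, where $q\ge2$;
\item[(D)] the binary words with exactly $k$ ones, where $q=2$;
\item[(P)] the permutations of $\{1,\dots,n\}$, written as words, where $q=n$.
\end{itemize}
Fix an integer $t\ge0$, called the strength. A \emph{pattern} is a pair $(I,w)$, where $I$ is a possibly empty set of at most $t$ positions and $w$ assigns a symbol to each of them. For a word $x$ and a list $X=(x_1,\dots,x_N)\in\Omega^N$, put
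\begin{equation}
\varphi(x)=\big(\mathbf 1\{x_I=w\}\big)_{(I,w)},\qquad \varphi(X)=\sum_{i=1}^N\varphi(x_i),
\end{equation}
and let $\mu$ be the mean of $\varphi$ under the uniform law on $\Omega$. The list is \emph{balanced} if
\begin{equation}\label{eq:bal}
\varphi(X)=N\mu .
\end{equation}
A balanced list is an orthogonal array in case (O), a $t$-design in case (D), and a $t$-wise uniform family of permutations in case (P).

The simplest way to look for a solution of (\ref{eq:bal}) is to draw the $N$ words independently. Kuperberg et al.\ (2017) proved a local limit theorem for this experiment, and deduced that solutions with $N\le(nq)^{O(t)}$ exist in all three cases. For partial Hadamard matrices, which correspond to (O) with $q=t=2$, such a theorem is due to de Launey and Levin (2010). The probability of success is exponentially small in the number of independent constraints, and Kuperberg et al.\ ask for an algorithmic version of their results.

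Particular solutions can be constructed in several cases. Harvey and Sahami (2024) give explicit orthogonal arrays of polynomial size over every alphabet, and Keevash (2014) constructs designs of fixed block size by a randomized method. For permutations, Alon and Lovett (2013) obtain $t$-wise uniform distributions of polynomial support, but with unequal weights. The recursive construction of Finucane et al.\ (2015) has equal weights and size exponential in $n$.

None of these methods aims at a \emph{typical} solution. Asymptotically uniform generators are known for problems of strength one, such as regular graphs (Steger and Wormald, 1999). In higher strength one can run a Markov chain whose moves preserve the pattern counts (Diaconis and Sturmfels, 1998), but we know of no polynomial mixing bound for $t\ge2$ when $n$ grows and $\Omega$ is exponentially large.

This paper gives a polynomial-time generator for all three types and every fixed $t$. It applies to every $N\ge(nq)^{C_t}$ for which (\ref{eq:bal}) has a solution, and its error in total variation is polynomially small in $N$. To our knowledge it is the first such generator in this regime, already for partial Hadamard matrices.

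The algorithm combines three existing ideas.
\begin{itemize}
\item Reserving a flexible part of a structure to correct the final error is the absorbing method (R\"odl et al., 2006). Our elementary corrections come from the finite differences used by Graver and Jurkat (1973) and Wilson (1973).
\item Generating an almost uniform object together with a trapdoor is an idea from lattice cryptography (Ajtai, 1999; Micciancio and Peikert, 2012). Hiding a planted solution by a second moment estimate goes back at least to Impagliazzo and Naor (1996).
\item A conditioned random walk can be followed for most of its length by a sequential Gaussian approximation; see Broniatowski and Caron (2014).
\end{itemize}
Our local limit theorem follows the Fourier method of Kuperberg et al.\ (2017), including their use of an integer decoder with small denominators. The new step is a recursion on $t$ that makes the absorber invisible although the constraints are nonlinear in the symbols.

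Section \ref{sec:alg} describes the algorithm and Section \ref{sec:acc} states its guarantees. Section \ref{sec:app} specializes them to the three types. The proofs are in the Appendix.

\subsection{Notation and definitions}

Let $p\ge2$ be an integer with $nq\le p$. We write $\poly$ for a positive quantity that is at most $p^{C}$, where $C$ depends only on $t$. Its value may change from one occurrence to the next. Constants in $O(\cdot)$ are absolute, and $\|\cdot\|$ is the Euclidean norm. The number $D$ of patterns is at most $p^{t+1}$.

Let $\Lambda\subset\Z^D$ be the lattice generated by the differences $\varphi(x)-\varphi(x')$. Let $V$ be its real span, $d=\dim V$, and $\det\Lambda$ its covolume in $V$. Since $\Lambda$ is integral, $\det\Lambda\ge1$. The covariance $\Gamma$ of $\varphi$ is regarded as a positive definite operator on $V$. For $r\in V$ and $j>0$ put
\begin{equation}
|r|_\Gamma^2=r^\tr\Gamma^{-1}r,\qquad
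h_j(r)=\frac{\det\Lambda}{(2\pi j)^{d/2}(\det\Gamma)^{1/2}}\exp\Big(-\frac{|r|_\Gamma^2}{2j}\Big).
\end{equation}

The base word $x_0$ is $0^n$, $1^k0^{n-k}$ or the identity, according to the type. The counts of any list of length $N$ lie in $N\varphi(x_0)+\Lambda$. The pair $(N,v)$ is \emph{admissible} if
\[
v\in N\varphi(x_0)+\Lambda\quad\text{and}\quad\|v-N\mu\|_\infty\le1 .
\]
We write $\pi_{N,v}$ for the uniform law on the \emph{fibre} $\{X\in\Omega^N:\varphi(X)=v\}$. Targets other than $N\mu$ are needed for the recursion.

A \emph{move} changes one symbol in case (O), and exchanges two different symbols of the word in cases (D) and (P). Any two words are joined by at most $n$ moves. An \emph{edge} is an ordered pair $e=(x,x')$ of words that differ by one move, and we put $g_e=\varphi(x')-\varphi(x)$.

Let $J$ be the set of positions at which $x$ and $x'$ differ. Write $x=(u,y)$ and $x'=(u',y)$, where $u,u'$ are the symbols on $J$. The set
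\[
\Omega_e=\{z:(u,z)\in\Omega\}=\{z:(u',z)\in\Omega\}
\]
is, after relabelling, a word space of the same type on $n-|J|$ positions. Up to relabelling it does not depend on $e$. In each of the three cases,
\begin{equation}\label{eq:dens}
|\Omega_e|\ge p^{-2}|\Omega| .
\end{equation}
For $t\ge1$, let $\psi$ be the pattern vector of $\Omega_e$ in strength $t-1$, and let $\mu'$ be its mean. A pattern that avoids $J$ is unaffected by the move, and any other pattern has at most $t-1$ positions outside $J$. Hence there is a linear map $T_e$ such that
\begin{equation}\label{eq:diff}
\varphi(u',z)-\varphi(u,z)=T_e\psi(z)\qquad\text{for all }z\in\Omega_e .
\end{equation}

Finally, let $E$ be the set of edges whose two ends are within $2t$ moves of $x_0$, and let $G$ be the matrix with columns $g_e$, $e\in E$. Then $|E|\le\poly$.

\section{Sampling with hidden switches}\label{sec:alg}

Suppose that $i$ words remain to be chosen, and that their counts should exceed $i\mu$ by $r$. The exact conditional law of the next word is governed by the probability of completing the list, which is close to a Gaussian density while $i$ is large. This approximation fails near the end of the list. We therefore use $h_{s+i}(r)$, with an extra variance $s$, and accept a final error of order $\sqrt s$. This error is then removed by a part of the list reserved for the purpose.

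A \emph{switch} for an edge $e$ is a pair of lists $(U^0,U^1)$ of equal length with
\begin{equation}\label{eq:switch}
\varphi(U^1)-\varphi(U^0)=g_e .
\end{equation}
The two ends of $e$ form a switch of length one, but they would be conspicuous in the output. We need switches in which each of $U^0$ and $U^1$, seen alone, looks like a list of independent uniform words.

By (\ref{eq:diff}), changing $u$ to $u'$ in some words and $u'$ to $u$ in others has an effect that depends only on counts of strength $t-1$. These counts can be prescribed by a recursive call. The words involved are then scattered among many independent ones.

We use two facts from Lemmas \ref{lem:gen} and \ref{lem:dec}. First, there is a computable positive integer $\tau\le\poly$ such that $(N,N\mu)$ is admissible whenever $\tau$ divides $N$. Let $\tau'$ be this integer for $\Omega_e$ in strength $t-1$. Second, a deterministic polynomial-time algorithm maps each $r\in\Lambda$ to a nonnegative integer vector $c(r)$ with
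\begin{equation}\label{eq:dec}
Gc(r)=r,\qquad\|c(r)\|_\infty\le\poly\,(1+\|r\|).
\end{equation}
The parameters are
\begin{equation}\label{eq:par}
\gamma_t=800^{-t},\qquad m=\lfloor N^{2\gamma_t}\rfloor,\qquad s=m^6,\qquad L=m^4,\qquad b=am^{13},
\end{equation}
where $a$ is the least multiple of $\tau'$ that is at least $m^{6/\gamma_{t-1}}$.

\medskip\noindent\hrulefill
\begin{center}\textbf{Algorithm 1: A Hidden Switch for the Edge $e=((u,y),(u',y))$}\end{center}

\noindent$\bullet$ Make two independent calls to Algorithm 2 on $\Omega_e$ in strength $t-1$, to obtain
\[
Z_+\in\Omega_e^{a+1}\ \text{ with }\ \psi(Z_+)=a\mu'+\psi(y),\qquad
Z_-\in\Omega_e^{a}\ \text{ with }\ \psi(Z_-)=a\mu'.
\]
The \emph{planted words} are $(u,z)$ for $z$ in $Z_+$, followed by $(u',z)$ for $z$ in $Z_-$.

\noindent$\bullet$ Form $2a+1$ groups of $b$ slots. Put the $i$th planted word in a uniformly chosen slot of the $i$th group, independently for each $i$. Fill all other slots with independent uniform words. Call this list $U^0$.

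\noindent$\bullet$ Obtain $U^1$ from $U^0$ by interchanging $u$ and $u'$ in the planted words. Return $(U^0,U^1)$.

\noindent\hrulefill\medskip

Suppose that $L$ switches have been drawn for each $e\in E$. For $c\in\{0,\dots,L\}^E$, let $A(c)$ be their concatenation in a fixed order, using $U^1$ for the first $c_e$ switches of $e$ and $U^0$ for the others. This list has length $B=|E|L(2a+1)b$, and
\begin{equation}\label{eq:abs}
\varphi(A(c))=\varphi(A(0))+Gc .
\end{equation}

\medskip\noindent\hrulefill
\begin{center}\textbf{Algorithm 2: Sampling the Fibre of an Admissible Pair $(N,v)$}\end{center}

\noindent$\bullet$ If $\Lambda=\{0\}$, which includes the case $t=0$, return $N$ independent uniform words.

\noindent$\bullet$ Run Algorithm 1 independently $L$ times for each $e\in E$. Put $M=N-B$ and $r_M=v-\varphi(A(0))-M\mu$. Let $Y$ be the empty list.

\noindent$\bullet$ For $i=M,\dots,1$, propose uniform words $x$ until one is accepted, with acceptance probability
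\begin{equation}\label{eq:acc}
\frac{h_{s+i-1}(r_i-\varphi(x)+\mu)}{2\,h_{s+i}(r_i)} .
\end{equation}
Append it to $Y$ and put $r_{i-1}=r_i-\varphi(x)+\mu$. If $|r_{i-1}|_\Gamma^2>m(s+i-1)$, discard the whole run, including the switches, and start again.

\noindent$\bullet$ Return $X=(A(c(r_0)),Y)$.

\noindent\hrulefill\medskip

At the end of a run, $r_0=v-\varphi(A(0))-\varphi(Y)$ belongs to $\Lambda$, so (\ref{eq:dec}) and (\ref{eq:abs}) give $\varphi(X)=v$. We check in the Appendix that $B<N$, that (\ref{eq:acc}) is a probability and that $\|c(r_0)\|_\infty\le L$.

\section{Accuracy of the sampler}\label{sec:acc}

The following condition is assumed. The constant $C_t$ is sufficiently large and depends only on $t$.

\medskip
\noindent\textbf{(A)} The space $\Omega$ has type (O), (D) or (P), with $nq\le p$. The pair $(N,v)$ is admissible, and $N\ge p^{C_t}$.
\medskip

For $v=N\mu$, admissibility is necessary for the fibre to be nonempty. The only real restriction in (A) is therefore the lower bound on $N$. The first result is the guarantee for the sampler.

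\begin{theo}\label{th:main}
Assume (A). Algorithm 2 runs in expected time polynomial in $N$ and returns a list $X$ with $\varphi(X)=v$. The law of $X$ is within $N^{-\gamma_t}$ of $\pi_{N,v}$ in total variation.
\end{theo}

The second says that the switches are hidden.

\begin{theo}\label{th:switch}
Assume (A) and $\Lambda\ne\{0\}$. For every $e\in E$, the output of Algorithm 1 satisfies (\ref{eq:switch}). The law of each of $U^0$ and $U^1$ is within $3m^{-6}$ of the uniform law on $\Omega^{(2a+1)b}$ in total variation.
\end{theo}

The two theorems are proved together in the Appendix, by induction on $t$.

For comparison, consider two simpler methods. Drawing independent lists until one is balanced succeeds with probability at most $2h_N(0)$ per trial, by Lemma \ref{lem:clt}. This is at most $N^{-d/4}$ under (A), and $d$ grows polynomially with $n$.

Alternatively, one could run Algorithm 2 with switches of length one. This finds a balanced list, but the list contains words within $2t$ moves of $x_0$. By Lemma \ref{lem:marg}, such a word occurs under $\pi_{N,v}$ with probability at most $N\poly/|\Omega|$. When $\Omega$ is exponentially large and $N$ is polynomial, the error in total variation of that method tends to one.

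\section{Application to arrays, designs and permutations}\label{sec:app}

Throughout this section $v=N\mu$. Theorem \ref{th:main} concerns ordered lists, in which words may repeat. By Lemma \ref{lem:marg}, a repetition has probability at most $N^2/|\Omega|$ under $\pi_{N,v}$. Suppose that $|\Omega|\ge N^3$. Rejecting lists with repetitions and forgetting the order then gives a balanced $N$-element \emph{subset} of $\Omega$, whose law is within $4N^{-\gamma_t}$ of the uniform law on all such subsets.

\subsection{Orthogonal arrays and partial Hadamard matrices}

In case (O), write $\beta\le\alpha$ if the word $\beta$ is obtained from $\alpha$ by replacing some symbols with $0$. Let $|\alpha|$ be the number of nonzero symbols, and put
\[
\Delta_\alpha=\sum_{\beta\le\alpha}(-1)^{|\alpha|-|\beta|}\varphi(\beta).
\]
Then $\Delta_\alpha\in\Lambda$ for $\alpha\ne x_0$, and $\Delta_\alpha=0$ for $|\alpha|>t$. Averaging the identity $\varphi(x)=\sum_{\alpha\le x}\Delta_\alpha$ gives $\mu=\sum_{|\alpha|\le t}q^{-|\alpha|}\Delta_\alpha$. Hence $(N,N\mu)$ is admissible whenever $q^t$ divides $N$.

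\begin{cor}
Let $n\ge t\ge1$ and $q\ge2$, and let $N\ge(nq)^{C_t}$ be a multiple of $q^t$. An orthogonal array of strength $t$ with $N$ runs, $n$ factors and $q$ levels can be sampled in expected time polynomial in $N$, within $N^{-\gamma_t}$ of the uniform law.
\end{cor}

Consider the $(n+1)\times N$ matrices with entries $\pm1$ and orthogonal rows, where $n\ge2$. Multiply each column by its first entry. This identifies such a matrix with a free choice of $N$ signs together with a binary orthogonal array of strength two with $n$ factors. These partial Hadamard matrices can therefore be sampled with the same accuracy for every $N\ge(2n)^{C_2}$ divisible by four.

\subsection{Designs and permutations}

In case (D), let $t\le k\le n-t$ and $N=\lambda\binom nt/\binom kt$ for a positive integer $\lambda$. Admissibility says that a $t$-$(n,k,\lambda)$ design with signed integer multiplicities exists. By Graver and Jurkat (1973) and Wilson (1973), this holds exactly when $\binom{k-i}{t-i}$ divides $\lambda\binom{n-i}{t-i}$ for $0\le i\le t$.

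\begin{cor}
Under these divisibility conditions, suppose that $N\ge(2n)^{C_t}$ and $\binom nk\ge N^3$. A simple $t$-$(n,k,\lambda)$ design can be sampled in expected time polynomial in $N$, within $4N^{-\gamma_t}$ of the uniform law. The block size $k$ may grow with $n$.
\end{cor}

In case (P), take for $N$ the least multiple of $\tau$ that is at least $n^{2C_t}$. Then $N$ is polynomial in $n$, and $n!\ge N^3$ for large $n$.

\begin{cor}
Fix $t\ge1$. For all large $n$, one can find in expected polynomial time a set of $n^{O_t(1)}$ permutations of $\{1,\dots,n\}$ whose uniform element maps every $t$-tuple of distinct points to an exactly uniform such tuple. The law of the set is within $4N^{-\gamma_t}$ of uniform among all such sets of the same size $N$.
\end{cor}

\section{Conclusion}

For every fixed strength, the three families of structures obtained by Kuperberg et al.\ (2017) can be found, and sampled with vanishing error, in polynomial time.

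Three limitations remain. The exponent $C_t$ grows quickly with $t$, whereas existence is known with an exponent linear in $t$. The theorem thus says nothing about Steiner systems or square Hadamard matrices, and its constants are not practical. The error is a fixed negative power of $N$, and we have not shown how to reduce it at fixed $N$ by spending more time. Finally, the recursion uses the degree-lowering identity (\ref{eq:diff}), so it does not cover the whole abstract framework of Kuperberg et al. It would be interesting to remove any of these restrictions.

\section{Appendix}

If $\Lambda=\{0\}$, every list lies in the fibre and we take $\tau=1$. We exclude this trivial case below. Expectations over words are uniform, and $S_j$ denotes the counts of $j$ independent uniform words. We use repeatedly that $\|\varphi(x)-\mu\|^2\le D$ and $\|g_e\|^2\le D$.

The first two lemmas describe the lattice.

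\begin{lem}\label{lem:gen}
The columns of $G$ generate $\Lambda$.
\end{lem}

\begin{proof}
Let $F$ be a vector-valued function on the subsets of a finite set $W$. Suppose that each coordinate of $F(S)$ depends on the membership in $S$ of at most $t$ elements. Its M\"obius coefficients then vanish on sets of size greater than $t$. Hence $F(W)$ is an integer combination of the values $F(S)$ with $|S|\le t$.

In cases (O) and (D), any word $x$ is obtained from $x_0$ by a set $W$ of moves on disjoint positions. Let $F(S)$ be the value of $\varphi$ after the moves in $S$. This expresses $\varphi(x)$ as an integer combination of pattern vectors of words within $t$ moves of $x_0$.

In case (P), write $x=\iota\circ\iota'$ as a product of two involutions. Applying the observation to the disjoint transpositions of $\iota'$ reduces to words $\iota\circ\sigma'$, where $\sigma'$ is a product of at most $t$ transpositions. For fixed $\sigma'$, each symbol of $\iota\circ\sigma'$ depends on at most one transposition of $\iota$. A second application reduces to products of at most $2t$ transpositions.

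In all cases the coefficients sum to one, because of the empty pattern. So $\varphi(x)-\varphi(x_0)$ is an integer combination of differences $\varphi(x')-\varphi(x_0)$ with $x'$ within $2t$ moves of $x_0$. Each of these is a sum of columns of $G$ along a shortest path.
\end{proof}

\begin{lem}\label{lem:dec}
One can compute in time $\poly$ a positive integer $\kappa\le\poly$ and an integer matrix $R$ of norm at most $\poly$ such that $GRr=\kappa r$ for all $r\in V$. Moreover:
\begin{enumerate}
\item[(i)] $\|\theta\|\le\poly\,\|G^\tr\theta\|$ for $\theta\in V$, and $\ker G$ is spanned by integer vectors of norm at most $\poly$;
\item[(ii)] there is a computable positive integer $\tau\le\poly$ with $\tau(\mu-\varphi(x_0))\in\Lambda$;
\item[(iii)] there is a deterministic polynomial-time map $r\mapsto c(r)\ge0$ satisfying (\ref{eq:dec}).
\end{enumerate}
\end{lem}

\begin{proof}
Consider the following group of symmetries fixing $x_0$.
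\begin{itemize}
\item In case (O), it permutes the positions and, separately at each position, the nonzero symbols.
\item In case (D), it permutes the first $k$ positions and the last $n-k$ positions.
\item In case (P), it acts by conjugation.
\end{itemize}
The group preserves $E$ and permutes the patterns. A pair of patterns involves at most $2t$ positions and $2t$ symbols, so the number of orbits of such pairs is bounded in terms of $t$ alone.

Every power of the symmetric integer matrix $GG^\tr$ has entries that are constant on these orbits. Its minimal polynomial therefore has degree bounded in terms of $t$. This polynomial is monic and integral, with simple roots in $[0,\poly]$. Remove the factor $z$ if it is present, and write the result as $\chi(z)=\chi(0)+z\chi_1(z)$. Its coefficients are at most $\poly$ in absolute value, and $\chi(GG^\tr)$ vanishes on $V$, the range of $G$. We may thus take
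\[
\kappa=|\chi(0)|,\qquad R=-\operatorname{sgn}(\chi(0))\,G^\tr\chi_1(GG^\tr).
\]

(i) For $\theta\in V$ we have $\kappa\|\theta\|^2=(G^\tr\theta)^\tr R\theta\le\|R\|\,\|G^\tr\theta\|\,\|\theta\|$. The matrix $\kappa I-RG$ is annihilated by $G$ and acts as multiplication by $\kappa$ on $\ker G$. Its columns therefore span $\ker G$.

(ii) The entries of $\mu$ have a common denominator $\delta\le p^t$. This is $q^t$ in case (O), and $n!/(n-\min(t,n))!$ otherwise. The vector $r=\delta(\mu-\varphi(x_0))$ is integral and lies in $V$, so $\kappa r=GRr\in\Lambda$. Take $\tau=\kappa\delta$.

(iii) By Lemma \ref{lem:gen}, $Gc=r$ has an integer solution. One can be found in deterministic polynomial time (Kannan and Bachem, 1979). Write it as $c_1+\kappa c_2$, where the entries of $c_1$ lie in $\{0,\dots,\kappa-1\}$. The vector $r'=Gc_2=(r-Gc_1)/\kappa$ is integral, lies in $V$ and has norm at most $\poly\,(1+\|r\|)$. Then $c_1+Rr'$ is an integer solution of the required size. Reversing an edge changes the sign of $g_e$, so negative coefficients can be transferred to the reversed edges.
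\end{proof}

The next three lemmas establish the local limit theorem. Let $|z|_\T$ be the distance from a real number $z$ to $2\pi\Z$. For a real function $F$ on a word space, put
\[
\sigma(F)=\big(\E\,|F(x)-F(x')|_\T^2\big)^{1/2},
\]
where $x$ and $x'$ are independent.

\begin{lem}\label{lem:rigid}
If $F=\theta^\tr\varphi$, then $|F(x)-F(x')|_\T\le(6p^2)^t\sigma(F)$ for all $x,x'\in\Omega$.
\end{lem}

\begin{proof}
We use induction on $t$, over all word spaces with $nq\le p$. For $t=0$ the function is constant.

Fix any edge $e$, not necessarily in $E$, and put $Q(z)=F(u',z)-F(u,z)$. By (\ref{eq:diff}), $Q$ is a linear function of $\psi$. If $z$ is uniform on $\Omega_e$, then by (\ref{eq:dens}) each of $(u,z)$ and $(u',z)$ has density at most $p^2$ with respect to the uniform law on $\Omega$. Comparing both with an independent uniform word gives
\[
\big(\E|Q(z)|_\T^2\big)^{1/2}\le2p\,\sigma(F).
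\]
So $\sigma(Q)\le4p\,\sigma(F)$, and $|Q(z)|_\T\le2p\,\sigma(F)$ for at least one $z$. By induction,
\[
\max_z|Q(z)|_\T\le\big(2+4(6p^2)^{t-1}\big)p\,\sigma(F)\le6p(6p^2)^{t-1}\sigma(F).
\]
This bounds the change of $F$ along every edge. Any two words are joined by at most $n\le p$ edges.
\end{proof}

Put $f(\theta)=\E\exp\big(\mathrm i\,\theta^\tr(\varphi-\mu)\big)$ and
\[
\Lambda^*=\{\theta\in V:\theta^\tr r\in2\pi\Z\text{ for all }r\in\Lambda\}.
\]
A nonzero $\theta\in\Lambda^*$ has $|\theta^\tr g_e|\ge2\pi$ for some $e$, so $\|\theta\|\ge2\pi/\sqrt D$.

\begin{lem}\label{lem:char}
There is $\rho\ge1/\poly$ such that, for all $\theta\in V$,
\[
1-|f(\theta)|^2\ge\rho^2\min\{1,\operatorname{dist}(\theta,\Lambda^*)\}^2 .
\]
The eigenvalues of $\Gamma$ lie in $[\rho^2,D]$.
\end{lem}

\begin{proof}
Let $F=\theta^\tr\varphi$ and $\sigma=\sigma(F)$. Then
\[
1-|f(\theta)|^2=\E\big[1-\cos(F(x)-F(x'))\big]\ge2\sigma^2/\pi^2 .
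\]
It suffices to show that $\operatorname{dist}(\theta,\Lambda^*)\le\poly\,\sigma$ whenever $\sigma$ is below a suitable threshold $1/\poly$.

By Lemma \ref{lem:rigid}, $G^\tr\theta\in\varepsilon+2\pi\Z^E$ for a vector $\varepsilon$ with $\|\varepsilon\|\le\poly\,\sigma$. Let $c$ be one of the integer vectors spanning $\ker G$ in Lemma \ref{lem:dec}(i). Since $c^\tr G^\tr\theta=0$, we have $c^\tr\varepsilon\in2\pi\Z$. Below the threshold we also have $|c^\tr\varepsilon|<2\pi$, so $c^\tr\varepsilon=0$.

Thus $\varepsilon$ is orthogonal to $\ker G$, and $\varepsilon=G^\tr\theta'$ for some $\theta'\in V$. Lemma \ref{lem:dec}(i) gives $\|\theta'\|\le\poly\,\sigma$, and Lemma \ref{lem:gen} gives $\theta-\theta'\in\Lambda^*$.

Letting $\theta\to0$ along a line gives the lower bound for $\Gamma$. The upper bound follows from $\|\varphi-\mu\|^2\le D$.
\end{proof}

In particular,
\begin{equation}\label{eq:peak}
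h_j(0)\ge(2\pi jD)^{-D/2}\qquad(j\ge1).
\end{equation}
Also $\det\Lambda\le D^{d/2}$, because $\Lambda$ contains $d$ independent columns of $G$. Hence $h_j(0)\le(\poly/j)^{d/2}$.

\begin{lem}\label{lem:clt}
For all integers $j$ above a threshold $\poly$, and all $w\in j\varphi(x_0)+\Lambda$,
\[
\big|\Pb(S_j=w)-h_j(w-j\mu)\big|\le j^{-1/4}h_j(0),\qquad\sum_{r\in\Lambda}h_j(r)\le1+\frac1j .
\]
\end{lem}

\begin{proof}
The Voronoi cell $\mathcal V$ of $\Lambda^*$ has volume $(2\pi)^d/\det\Lambda$. With $r=w-j\mu$, Fourier inversion gives
\[
\Pb(S_j=w)=\frac1{|\mathcal V|}\int_{\mathcal V}f(\theta)^je^{-\mathrm i\theta^\tr r}\,d\theta,\qquad
h_j(r)=\frac1{|\mathcal V|}\int_Ve^{-j\theta^\tr\Gamma\theta/2}e^{-\mathrm i\theta^\tr r}\,d\theta .
\]
Put $\eta=j^{-9/20}$. For $j$ above the threshold, the ball of radius $\eta$ lies in $\mathcal V$. On this ball, Taylor's formula gives $\log f(\theta)=-\theta^\tr\Gamma\theta/2+O(D^{3/2}\eta^3)$. The contributions of the ball to the two expressions thus differ by $O(D^{3/2}j^{-7/20})h_j(0)$.

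On the rest of $\mathcal V$ we have $\operatorname{dist}(\theta,\Lambda^*)=\|\theta\|\ge\eta$. By Lemma \ref{lem:char}, this region contributes at most $\exp(-\rho^2j^{1/10}/2)$ to the first expression. The complement of the ball contributes at most $2^{d/2}\exp(-\rho^2j^{1/10}/4)h_j(0)$ to the second. In view of (\ref{eq:peak}), the three errors sum to at most $j^{-1/4}h_j(0)$ once $j\ge\poly$.

By Poisson summation, $\sum_{r\in\Lambda}h_j(r)=\sum_{\theta\in\Lambda^*}e^{-j\theta^\tr\Gamma\theta/2}$. Distinct points of $\Lambda^*$ are at distance at least $\zeta=2\pi/\sqrt D$. By comparing volumes, at most $(2i+3)^d$ of them have norm in $[i\zeta,(i+1)\zeta)$. The sum is therefore at most
\[
1+\sum_{i\ge1}(2i+3)^D\exp(-j\rho^2\zeta^2i^2/2),
\]
which is at most $1+1/j$ once $j\ge\poly$.
\end{proof}

The following consequence is used both to hide the switches and to compare the output with its target.

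\begin{lem}\label{lem:marg}
Let $(N,v)$ be admissible, with $N$ above a threshold $\poly$. Then
\begin{equation}\label{eq:mass}
\Pb(S_N=v)=\big(1+O(N^{-1/4})\big)h_N(0)>0 .
\end{equation}
Under $\pi_{N,v}$, the words at any $\ell$ specified places of the list have a joint density at most $2^\ell$ with respect to the uniform law on $\Omega^\ell$. If $\ell\le N^{1/10}$, this density is at most $2$.
\end{lem}

\begin{proof}
Since $|v-N\mu|_\Gamma^2\le\poly$, (\ref{eq:mass}) follows from Lemma \ref{lem:clt}. The density at $Z\in\Omega^\ell$ is
\[
\Pb\big(S_{N-\ell}=v-\varphi(Z)\big)\big/\Pb(S_N=v).
\]
For $\ell\le N^{1/10}$, Lemma \ref{lem:clt} bounds it by $(1+O(N^{-1/4}))(1-\ell/N)^{-d/2}\le2$. For larger $\ell$, bound the numerator by one and use (\ref{eq:peak}). The density is then at most $2(2\pi ND)^{D/2}\le2^{N^{1/10}}\le2^\ell$.
\end{proof}

The last lemma controls one step of the sequential stage. Let $K\le\poly$ satisfy $K\ge1$ and $|\varphi(x)-\mu|_\Gamma\le K$ for all $x$, as Lemma \ref{lem:char} permits. Since $\E|\varphi-\mu|_\Gamma^2=d$, we have $d\le K^2$.

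\begin{lem}\label{lem:step}
Let $m\ge1$ and $j\ge2$, and suppose that $\epsilon=K\sqrt{m/j}\le1/10$. For $r\in V$ with $|r|_\Gamma^2\le mj$, put
\[
H(x)=h_{j-1}(r-\varphi(x)+\mu)/h_j(r).
\]
Then $1/2\le H(x)\le2$ for every $x$, and $\E H=1+O(\epsilon^3)$.
\end{lem}

\begin{proof}
With $\xi=\varphi(x)-\mu$ we have $\log H=H_1+H_2$, where
\[
H_1=\frac{r^\tr\Gamma^{-1}\xi}{j-1},\qquad
H_2=\frac d2\log\frac j{j-1}-\frac{|r|_\Gamma^2}{2j(j-1)}-\frac{|\xi|_\Gamma^2}{2(j-1)} .
\]
The bounds $|H_1|\le2\epsilon$ and $|H_2|\le3\epsilon^2$ give the first claim. They also give $H=1+H_1+H_2+H_1^2/2+O(\epsilon^3)$.

Now $\E H_1=0$, $\E H_1^2=|r|_\Gamma^2/(j-1)^2$ and $\E|\xi|_\Gamma^2=d$. Hence
\[
\E\Big[H_2+\frac{H_1^2}2\Big]=\frac d2\Big(\log\frac j{j-1}-\frac1{j-1}\Big)+\frac{|r|_\Gamma^2}{2j(j-1)^2}
=O\Big(\frac{d+m}{j^2}\Big)=O(\epsilon^4).\qedhere
\]
\end{proof}

We now prove the two theorems. Theorem \ref{th:main} is immediate for $t=0$. Let $t\ge1$, and assume that it holds in strength $t-1$.

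Choose $C_t$ so large that $m^{1/10}$ exceeds $\log N$, $p^{C_{t-1}}$ and each of the finitely many quantities $\poly$ used in the proof. These include the quantities for $\Omega_e$ in strength $t-1$, and any constant depending only on $t$. Then $a\le2m^{6/\gamma_{t-1}}$ and $|E|L\le m^5$. Since $2\gamma_t=\gamma_{t-1}/400$,
\begin{equation}\label{eq:size}
s\le B\le3a^2m^{18}\le m^{40/\gamma_{t-1}}\le N^{1/10}.
\end{equation}

\subsection{Proof of Theorem \ref{th:switch}}

The pair $(a,a\mu')$ is admissible for $\Omega_e$ because $\tau'$ divides $a$. The pair $(a+1,a\mu'+\psi(y))$ is then admissible too, since $\|\psi(y)-\mu'\|_\infty\le1$. Both recursive calls therefore satisfy (A) in strength $t-1$. Each returns a list with exactly the prescribed counts, and has error at most $a^{-\gamma_{t-1}}\le m^{-6}$. By (\ref{eq:diff}),
\[
\varphi(U^1)-\varphi(U^0)=T_e\big(\psi(Z_+)-\psi(Z_-)\big)=T_e\psi(y)=g_e .
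\]

At a cost of $2m^{-6}$ in total variation, we may suppose that $Z_+$ and $Z_-$ are exactly uniform on their fibres. We treat $U^0$; the argument for $U^1$ is the same.

For $S\subset\{1,\dots,2a+1\}$, let $\phi_S$ be the joint density of the planted words with indices in $S$, relative to independent uniform words of $\Omega$. Lemma \ref{lem:marg}, the independence of $Z_+$ and $Z_-$, and (\ref{eq:dens}) give
\[
\phi_S\le(2p^2)^{|S|},\qquad\text{and hence}\qquad\E\phi_S^2\le(2p^2)^{|S|}.
\]

Let $\omega$ be the choice of slots, and let $\Phi_\omega$ be the density of $U^0$ given $\omega$. The density of $U^0$ is the average $\Phi$ of the $\Phi_\omega$. Take two choices $\omega,\omega'$ that agree exactly in the groups indexed by $S$. Integrating out the slots used by only one of them gives $\E[\Phi_\omega\Phi_{\omega'}]=\E\phi_S^2$.

For independent choices, $|S|$ is binomial with parameters $2a+1$ and $1/b$. Therefore
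\[
\E(\Phi-1)^2\le\Big(1+\frac{2p^2}b\Big)^{2a+1}-1\le\exp(6p^2m^{-13})-1\le m^{-12}.
\]
By the Cauchy--Schwarz inequality, the distance to the uniform law is at most $m^{-6}$. Adding the error of the two recursive calls proves the theorem.\hfill$\square$

\subsection{Proof of Theorem \ref{th:main}}

\emph{The sequential stage.} Condition on the switches, and consider one run. Whatever their values,
\[
r_M=(v-N\mu)-\big(\varphi(A(0))-B\mu\big)
\]
lies in $V$ and satisfies $|r_M|_\Gamma^2\le\poly\,(B+1)^2\le N^{1/4}$. In particular $|r_M|_\Gamma^2\le m(s+M)$. Together with (\ref{eq:size}), this gives
\begin{equation}\label{eq:start}
h_{s+M}(r_M)=\big(1+O(1/m)\big)h_N(0).
\end{equation}

Every step that is executed starts from a state with $|r_i|_\Gamma^2\le m(s+i)$. Lemma \ref{lem:step} applies with $j=s+i$, because $K\sqrt{m/s}=Km^{-5/2}\le1/10$. So (\ref{eq:acc}) lies in $[1/4,1]$, and the accepted word has density $H/\E H$. The errors are summable:
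\[
\sum_{j>s}K^3(m/j)^{3/2}\le2K^3m^{-3/2}=O(1/m).
\]
The product of the ratios $H$ telescopes. By (\ref{eq:start}), any sequence of $M-i$ words that the run can produce has conditional probability at most
\begin{equation}\label{eq:path}
\big(1+O(1/m)\big)\,|\Omega|^{-(M-i)}\,\frac{h_{s+i}(r_i)}{h_N(0)} .
\end{equation}

If the run is discarded on reaching $r_i$, then $h_{s+i}(r_i)/h_N(0)\le N^{D/2}e^{-m/2}$. Summing (\ref{eq:path}) over such sequences and over $i$ gives
\begin{equation}\label{eq:fail}
\Pb(\text{the run is discarded})\le2N^{1+D/2}e^{-m/2}\le1/m .
\end{equation}
Otherwise $r_0$ belongs to $\mathcal R=\{r\in\Lambda:|r|_\Gamma^2\le ms\}$. For $r\in\mathcal R$ we have $\|r\|\le\sqrt D\,m^{7/2}$, so (\ref{eq:dec}) gives $\|c(r)\|_\infty\le m^4=L$. The output is thus well defined and lies in the fibre.

\medskip
\emph{The law of the reserved part.} For a fixed $r\in\mathcal R$, the list $A(c(r))$ contains one specified member of each of at most $m^5$ independent switches. By Theorem \ref{th:switch}, its law $\nu_r$ is within $3/m$ of the uniform law on $\Omega^B$. The same is therefore true of the mixture
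\[
\nu=\frac{\sum_{r\in\mathcal R}h_s(r)\,\nu_r}{\sum_{r\in\mathcal R}h_s(r)} .
\]
By Lemma \ref{lem:clt}, the denominator is at most $1+1/s$.

\medskip
\emph{Comparison with the target.} Fix $(A,Y)\in\Omega^B\times\Omega^M$ in the fibre. A run returns it only if, for some $r\in\mathcal R$, the switches satisfy $A(c(r))=A$ and the sequential stage produces $Y$ with $r_0=r$.

The bound (\ref{eq:path}) holds for every value of the switches. Apply it with $i=0$, average over the switches and sum over $r$. Then divide by the probability of success, which is controlled by (\ref{eq:fail}). The law $P$ of the final output satisfies
\[
P(A,Y)\le\big(1+O(1/m)\big)\frac{|\Omega|^{-M}\,\nu(A)}{h_N(0)} .
\]
On the other hand, $\pi_{N,v}(A,Y)=|\Omega|^{-N}/\Pb(S_N=v)$. By (\ref{eq:mass}), there is $\delta=O(1/m)$ such that
\[
P(A,Y)\le(1+\delta)\,|\Omega|^B\nu(A)\,\pi_{N,v}(A,Y).
\]
By (\ref{eq:size}) and Lemma \ref{lem:marg}, the first $B$ words equal $A$ with probability at most $2|\Omega|^{-B}$ under $\pi_{N,v}$. Summing first over $Y$, we obtain
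\[
d_{\mathrm{TV}}(P,\pi_{N,v})=\sum_{A,Y}\big(P-\pi_{N,v}\big)_+(A,Y)
\le2\sum_A\big((1+\delta)\nu(A)-|\Omega|^{-B}\big)_+\le2\delta+\frac6m .
\]
Since $m=\lfloor N^{2\gamma_t}\rfloor$, this is at most $N^{-\gamma_t}$ when $C_t$ is large enough.

\medskip
\emph{Running time.} The entries of $\mu$ and $\Gamma$ are explicit rational numbers, and all matrices have dimension at most $\poly\le N$. A run makes at most $2m^5$ recursive calls, each for a list of length at most $N^{1/10}$. Each of the $M$ sequential steps uses at most four proposals on average.

The determinants cancel in (\ref{eq:acc}), which can therefore be computed to $\ell$ bits in time polynomial in $N$ and $\ell$. The acceptance test is carried out exactly, in expected polynomial time, by revealing the bits of a uniform number until the comparison is decided. Uniform words can likewise be generated from fair bits in expected polynomial time. By (\ref{eq:fail}), the expected number of runs is at most two. The expected running time is thus polynomial in $N$, which completes the induction.\hfill$\square$

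\end{document}
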